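\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\m}{\mathfrak m}
\newcommand{\F}{\mathrm F}
\newcommand{\dd}{\mathrm d}

\begin{document}
\title[Chaotic states and path groups]{Modular structure of chaotic states and the commutation theorem for path groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The von Neumann algebra of the regular representation of the group of finite-energy paths in a connected Lie group $G$, acting in $L^2$ of Wiener measure, is determined. For a bi-invariant metric this is the Fock representation of a Gaussian chaotic state, the energy state. Its modular operator is found in closed form, in terms of a non-adapted annihilation integral which generates a Heisenberg algebra with its adjoint.

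It follows that the left and right regular representations generate each other's commutants. For compact semisimple $G$ they generate the injective factor of type $\mathrm{III}_1$. The same is proved for loop groups with pinned Wiener measure, and this factor is shown to be generated by the energy representation of every connected one-dimensional manifold.

For an arbitrary connected Lie group and an arbitrary inner product on its Lie algebra, the commutant of the right translations is generated by the non-singular left translations. This proves Ismagilov's conjectured irreducibility criterion for these Wiener measures.
\end{abstract}
\maketitle

\section*{Introduction. The von Neumann algebra of a chaotic state}

Belavkin \cite{Be} represents a conditionally positive function $l$ on a $\star$-monoid by triangular matrices, and obtains by exponentiation the Fock representation of the chaotic state $\exp\int l(g(x))\dd x$. The construction leaves open which von Neumann algebra results. We answer this question for the basic non-commutative Gaussian state on the time axis, using his other main tool, the non-adapted integral on the space of chains.

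Let $G$ be a connected Lie group, written in matrix notation, with an inner product on its Lie algebra $\g$. Let $\mathcal G$ be the group of absolutely continuous paths $g:[0,T]\to G$ with $g_0=e$ and $g'g^{-1}\in L^2$. Suppose first that the inner product is $\Ad$-invariant. Then $l(p,k)=-|p|^2/8$ is conditionally positive on $\g\rtimes G$. Evaluating its chaotic state on the jets $(g'g^{-1},g)$ gives the \emph{energy state}
\[
\varphi(g)=\exp\Big\{-\frac18\int_0^T|g'g^{-1}|^2\dd t\Big\}.
\]
Its Fock representation acts on exponential vectors by
\begin{equation}\label{energy}
L(g)\mathrm e(v)=\exp\{-\tfrac12\|u\|^2-\langle u,\Ad(g)v\rangle\}\,\mathrm e(u+\Ad(g)v),\qquad u=\tfrac12g'g^{-1}.
\end{equation}

The same formula defines the \emph{energy representation} of $C_c^\infty(X,G)$ for any Riemannian manifold $X$ \cite{Is,GGV,AH}. For compact semisimple $G$ it is irreducible when $\dim X\ge3$ \cite{AHT,Wa}. In dimension one it is reducible \cite{AHT}. There \eqref{energy} is the left regular representation of $\mathcal G$ in $L^2$ of Wiener measure on $G$ \cite{AH,ADGV}, and it commutes with the right regular representation $R$. Put
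\[
M=L(\mathcal G)'',\qquad N=R(\mathcal G)''.
\]

For a locally compact group the equality $M'=N$ is a starting point of harmonic analysis. Its proof uses Haar measure and convolution, neither of which is available for $\mathcal G$. Albeverio, H{\o}egh-Krohn, Testard and Vershik \cite{AHTV} studied the decomposition of the one-dimensional energy representations. For $G=SU(2)$ they proved factoriality, and type III in the case of the line. Cyclicity of the vacuum is proved in \cite{HS,ADGV}. We know of no earlier proof of factoriality or of $M'=N$ for general compact semisimple $G$, and of no determination of the modular operator or the Connes type for any such $G$.

We prove the following.

\begin{enumerate}
\item[(A)] For an invariant inner product the modular conjugation of $\varphi$ is induced by inversion of paths, so that $M'=N$. The modular operator is
\begin{equation}\label{Delta}
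\Delta=\exp\{2(Y+Y^*)-2H\},
\end{equation}
where $Y$ is the annihilation integral \eqref{YH}, and $H=[Y,Y^*]$ commutes with $Y$. If $G$ is compact semisimple, then $M$ is the injective factor $\mathcal R_\infty$ of type $\mathrm{III}_1$ (Theorems \ref{T1} and \ref{T2}).

\item[(B)] For compact semisimple $G$, the two regular representations of the based loop group in $L^2$ of pinned Wiener measure generate mutual commutants isomorphic to $\mathcal R_\infty$. The energy representations of the open interval, the circle, the half-line and the line all generate $\mathcal R_\infty$ (Theorems \ref{T3} and \ref{T4}).

\item[(C)] For any connected $G$ and any inner product, let $K$ be the group of those $k$ for which $\Ad k$ is orthogonal. Then $N'$ is generated by left translations by paths in $K$. The representation $R$ is irreducible if $K$ is discrete, generates $\mathcal R_\infty$ if the Lie algebra of $K$ is non-zero and semisimple, and is not factorial otherwise (Theorem \ref{T5} and Corollary \ref{C1}).
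\end{enumerate}

The idea is as follows. Inversion acts on $u=\frac12g'g^{-1}$ by the non-linear substitution $u\mapsto-\Ad(g^{-1})u$. Apart from the sign, the corresponding linear map of exponential vectors is $e^{2Y}$. Here $Y$ integrates the total angular momentum of the \emph{future} against the annihilation process. Because the action map $\g\otimes V\to V$ of any $G$-module is equivariant, the commutator of $Y$ and $Y^*$ reduces to its It\^o term. The polar decomposition then becomes a computation with one Gaussian variable.

Part 1 proves (A), and Part 2 deduces (B) and (C).

\part{The modular operator of the energy state}

\section{Introduction}

In this part the inner product is $\Ad$-invariant, $0<T<\infty$, and $(X_\alpha)$ is an orthonormal basis of $\g$. Semisimple groups are understood to be non-trivial.

A \emph{chain} is a finite set $\omega=\{t_1<\dots<t_n\}\subset(0,T)$. As in \cite{Be}, the Fock space $\F$ consists of the square-integrable functions $\omega\mapsto\xi(\omega)\in\g_{\mathbb C}^{\otimes\omega}$, with Lebesgue measure on each simplex and unit mass at $\emptyset$. The exponential vector is $\mathrm e(u)(\omega)=\bigotimes_{t\in\omega}u(t)$. Its $n$-particle part is $\mathrm e_n(u)$, and $\Omega=\mathrm e(0)$ is the vacuum. The vectors $\mathrm e(u)$ with real $u\in L^2([0,T];\g)$ are total in $\F$, and the $\mathrm e_n(u)$ are total in the $n$-particle space.

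Let $B$ be standard Brownian motion in $\g$. Let $\mu$ be the law, on the space $\mathcal W$ of continuous paths, of the solution of the Stratonovich equation
\begin{equation}\label{BM}
\dd b=(\circ\dd B)\,b,\qquad b_0=e.
\end{equation}
The processes $b$ and $B$ determine one another. For adapted real $v$ put
\[
\mathcal E(v)=\exp\Big\{\int_0^T\langle v,\dd B\rangle-\frac12\int_0^T|v|^2\dd t\Big\}.
\]
We identify $\F$ with $L^2(\mathcal W,\mu)$ by $\mathrm e(u)=\mathcal E(u)$.

The following facts can be found in \cite{ADGV}. The measure $\mu$ is invariant under $b\mapsto b^{-1}$, and this map replaces $\dd B$ by $-\Ad(b^{-1})\dd B$. It is quasi-invariant under left and right translations by $\mathcal G$. The operator \eqref{energy} is $F(b)\mapsto F(g^{-1}b)$, multiplied by the square root of the Radon--Nikodym derivative. With
\[
(JF)(b)=\overline{F(b^{-1})},
\]
the right regular representation is $R(g)=JL(g)J$, and it commutes with $L$. By \eqref{energy}, $L(g_n)\to L(g)$ strongly whenever $g_n\to g$ pointwise and $g_n'g_n^{-1}\to g'g^{-1}$ in $L^2$.

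We use three standard results on von Neumann algebras, all acting in separable spaces; see \cite{Ta}.

\begin{enumerate}
\item[(F1)] Let $\Omega$ be cyclic and separating for $Q$. The map $a\Omega\mapsto a^*\Omega$, for $a$ in a weakly dense unital $*$-subalgebra, is closable. Its closure does not depend on the subalgebra, and the factors of its polar decomposition $J\Delta^{1/2}$ satisfy $JQJ=Q'$ and $\Delta^{it}Q\Delta^{-it}=Q$. The modular group fixes the centre and commutes with state-preserving automorphisms. The modular operator of an invariant subalgebra is the restriction of $\Delta$.

\item[(F2)] If the fixed-point algebra of the modular group is a factor, then Connes' invariant $S(Q)$ is the spectrum of $\Delta$. The set $S(Q)\setminus\{0\}$ is a closed subgroup of $(0,\infty)$, and type $\mathrm{III}_1$ means that it is the whole group \cite{Co1}. The commutant of a $\mathrm{III}_1$ factor is a $\mathrm{III}_1$ factor.

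\item[(F3)] An algebra $Q\subset\mathcal B(\mathcal H)$ is injective if it is the range of a norm-one projection. Injectivity passes to commutants, tensor products and weak closures of increasing unions. Up to isomorphism there is just one injective $\mathrm{III}_1$ factor, the Araki--Woods factor $\mathcal R_\infty$ \cite{Co2,Ha}.
\end{enumerate}

\section{A Heisenberg algebra of non-adapted integrals}

Let $\pi$ be a unitary representation of $G$ in a finite-dimensional space $V$. Write $\F\otimes V=\bigoplus_n\F_n$ for the decomposition by particle number, and $\mathcal D$ for the algebraic direct sum. We order the factors of $\g_{\mathbb C}^{\otimes\omega}\otimes V$ by time, placing $V$ at time $T$.

For $t\notin\omega$, let $\Lambda_t(X)$ be the action of $X\in\g_{\mathbb C}$ on the product of all factors later than $t$. Define the Casimir operator and the contraction
\begin{gather*}
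C_t=-\sum_\alpha\Lambda_t(X_\alpha)^2\ge0,\\
y_t:\g_{\mathbb C}^{\otimes(\omega\cup t)}\otimes V\to\g_{\mathbb C}^{\otimes\omega}\otimes V,\qquad
y_t(\zeta\otimes X\otimes\eta)=-\zeta\otimes\Lambda_t(X)\eta .
\end{gather*}
Here $X$ stands at time $t$, while $\zeta$ and $\eta$ collect the earlier and the later factors. Put
\begin{equation}\label{YH}
(Y\xi)(\omega)=\int_0^Ty_t\,\xi(\omega\cup t)\dd t,\qquad
(H\xi)(\omega)=\Big(\int_0^TC_t\dd t\Big)\xi(\omega).
\end{equation}
Thus $Y=-\sum_\alpha\int\Lambda_t(X_\alpha)\dd A_\alpha(t)$ is an annihilation integral in the sense of \cite{Be}, with an anticipating integrand.

The norms of $y_t$ and $C_t$ are bounded in terms of $|\omega|$. Hence $Y:\F_n\to\F_{n-1}$ and $H:\F_n\to\F_n$ are bounded, and $H$ defines a non-negative self-adjoint operator in $\F\otimes V$. The adjoint of $Y$ on $\mathcal D$ is
\[
(Y^*\xi)(\omega)=\sum_{t\in\omega}y_t^*\xi(\omega\setminus t).
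\]

Commutativity of nested Casimir operators is familiar from the coupling of angular momenta. The next lemma extends it to the contractions.

\begin{lemma}\label{L1}
For $s\ne t$,
\begin{equation}\label{local}
y_sy_t=y_ty_s,\quad y_sy_t^*=y_t^*y_s,\quad y_sC_t=C_ty_s,\quad C_sC_t=C_tC_s,
\end{equation}
and $y_ty_t^*=C_t$. On $\mathcal D$ we have
\begin{equation}\label{CCR}
YY^*-Y^*Y=H,\qquad HY=YH,\qquad HY^*=Y^*H.
\end{equation}
\end{lemma}

\begin{proof}
Let $s<t$. Each of $y_t$, $y_t^*$ and $C_t$ acts only on factors later than $s$, and is $G$-equivariant as a map on those factors. It therefore commutes with every $\Lambda_s(X)$, and so with $y_s$, $y_s^*$ and $C_s$. This gives \eqref{local} for both orders of $s$ and $t$.

The operators $\Lambda_t(X_\alpha)$ are skew-adjoint, so
\[
y_t^*(\zeta\otimes\eta)=\sum_\alpha\zeta\otimes X_\alpha\otimes\Lambda_t(X_\alpha)\eta ,
\]
whence $y_ty_t^*=C_t$. Now
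\[
(YY^*\xi)(\omega)=\int_0^Ty_ty_t^*\xi(\omega)\dd t+\sum_{s\in\omega}\int_0^Ty_ty_s^*\,\xi((\omega\setminus s)\cup t)\dd t .
\]
The first term is $(H\xi)(\omega)$. By \eqref{local} the second is $(Y^*Y\xi)(\omega)$. The remaining identities follow by integrating $y_sC_t=C_ty_s$ and taking adjoints.
\end{proof}

On $\mathcal D$ the series $e^Y$ terminates. We now give a precise meaning to \eqref{Delta}.

\begin{lemma}\label{L2}
There is a positive non-singular self-adjoint operator $\Delta_V$ in $\F\otimes V$ with the following properties.
\begin{enumerate}
\item[(a)] $\mathcal D$ lies in the domain of $\Delta_V^{1/2}$, and
\begin{equation}\label{Wick}
\langle\eta,\Delta_V^{1/2}\xi\rangle=\langle e^Y\eta,e^{-H/2}e^Y\xi\rangle,\qquad\xi,\eta\in\mathcal D.
\end{equation}
\item[(b)] If $\mathcal P_n$ is a dense subspace of $\F_n$ for each $n$, then the algebraic sum of the $\mathcal P_n$ is a core for $\Delta_V^{1/2}$.
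\item[(c)] $\Delta_V$ is the identity on $\ker H$ and has no eigenvectors orthogonal to $\ker H$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{CCR}, the spectral projections of $H$ commute with $Y$ and $Y^*$ on $\mathcal D$. They also preserve each $\F_n$.

If $\xi\in\mathcal D$ and $H\xi=0$, then $y_t^*\xi(\omega)=0$ almost everywhere. Hence $Y^*\xi=0$, and then $Y\xi=0$ by \eqref{CCR}. We put $\Delta_V=1$ on $\ker H$.

Let $E$ be the spectral projection of $H$ for one of the intervals $(2^j,2^{j+1}]$, $j\in\mathbb Z$. On $E\mathcal D$ the operator $A=H^{-1/2}Y$ satisfies $AA^*-A^*A=1$. In particular $A^*$ is bounded below, so
\[
E\F_n=\mathcal N_n\oplus A^*E\F_{n-1},\qquad\mathcal N_n=\ker A\cap E\F_n .
\]
By induction, $E\F_n$ is the sum of the spaces $A^{*m}\mathcal N_{n-m}$, $0\le m\le n$. For $\nu,\nu'$ annihilated by $A$, the commutation relation gives
\[
\langle A^{*m}\nu,A^{*m'}\nu'\rangle=\delta_{mm'}\,m!\,\langle\nu,\nu'\rangle .
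\]

Put $\mathcal N=\bigoplus\mathcal N_n$. Let $\lambda$ be the standard Gaussian measure on $\mathbb R$, with monic Hermite polynomials $\mathrm{He}_m$. The correspondence $A^{*m}\nu\mapsto\mathrm{He}_m(x)\nu$ identifies the range of $E$ with $L^2(\lambda;\mathcal N)$. Under it $A=\dd/\dd x$ and $A+A^*=x$, the operator $H$ acts in $\mathcal N$, and $E\mathcal D$ becomes the space of polynomials with coefficients in the algebraic sum of the $\mathcal N_n$. On this block define
\begin{equation}\label{block}
(\Delta_V^{1/2}\xi)(x)=\exp\{x\sqrt H-H\}\,\xi(x),
\end{equation}
with its maximal domain, and take the direct sum over the blocks.

On polynomials, $e^Y$ is translation by $\sqrt H$. So \eqref{Wick} follows from the spectral theorem and the identity
\[
\int p(x)e^{x\sqrt h-h}\lambda(\dd x)=e^{-h/2}\int p(x+\sqrt h)\lambda(\dd x)
\]
for polynomials $p$. The components of a vector in $\F_n$ have degree at most $n$, and their coefficients lie in the spectral subspace $H\le\|H|_{\F_n}\|$. Therefore \eqref{block} is bounded on $\F_n$, uniformly over the blocks. This proves (a).

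On a fixed block the graph norm of \eqref{block} is dominated by the norm of $L^2((1+e^{c|x|})\lambda;\mathcal N)$ for some $c$. This space is a core, since it contains the functions of bounded support. Polynomials are dense in it, since the measure has exponential moments. Hence $\mathcal D$ is a core, and boundedness on each $\F_n$ gives (b).

Finally, $e^{x\sqrt h-h}$ is strictly increasing in $x$ for every $h>0$. The spectral theorem for $H$ and Fubini's theorem give (c).
\end{proof}

The operator $e^Y$ is a chronological product which can be summed. For real $u$ and $f\in V$, let $\gamma=\gamma^u$ solve $\gamma'=-\gamma u$, $\gamma_0=e$, and put
\begin{equation}\label{Phi}
\Phi(u,f)=\mathrm e(\Ad(\gamma)u)\otimes\pi(\gamma_T)f .
\end{equation}

\begin{lemma}\label{L3}
The map $\mathbb R\ni s\mapsto\Phi(su,f)$ is smooth, and its $n$th Taylor coefficient at zero is $e^Y(\mathrm e_n(u)\otimes f)$.
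\end{lemma}

\begin{proof}
The path $\gamma=\gamma^{su}$ depends smoothly on $s$ in the uniform norm, and $v\mapsto\mathrm e(v)$ is smooth. This gives the first assertion.

Fix $\omega=\{t_1<\dots<t_m\}$ and set
\[
P(t)=\bigotimes_{i=1}^m\Ad(\gamma_{t\wedge t_i})\otimes\pi(\gamma_t).
\]
Then $\Phi(su,f)(\omega)=s^mP(T)(\mathrm e_m(u)\otimes f)(\omega)$. Since $P'(t)=-sP(t)\Lambda_t(u(t))$,
\[
P(T)=\sum_{j\ge0}(-s)^j\int_{r_1<\dots<r_j}\Lambda_{r_1}(u(r_1))\cdots\Lambda_{r_j}(u(r_j))\,\dd r .
\]
On the other hand, the contractions commute, so
\[
\frac1{j!}(Y^j\xi)(\omega)=\int_{r_1<\dots<r_j}y_{r_1}\cdots y_{r_j}\,\xi(\omega\cup\{r_1,\dots,r_j\})\,\dd r .
\]
In this product the latest point is removed first. Hence each $y_{r_i}$ applies $\Lambda_{r_i}$ only to factors belonging to $\omega$ and to $V$. Taking $\xi=\mathrm e_{m+j}(u)\otimes f$ and comparing, we see that the $m$-particle part of $\Phi(su,f)$ is
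\[
\sum_{j\ge0}\frac{s^{m+j}}{j!}\,Y^j(\mathrm e_{m+j}(u)\otimes f).
\]
It remains to collect the terms with $m+j=n$.
\end{proof}

\section{Polar decomposition of the inversion and the type of the algebra}

For loop groups we shall need an algebra which also contains functions of the end point. If $G$ is compact, let $\pi$ be the left regular representation in $L^2(G)$, with normalized Haar measure. In $\F\otimes L^2(G)=L^2(\mathcal W\times G)$ define
\[
\tilde L(g)=L(g)\otimes\pi(g_T),\qquad(\tilde JF)(b,k)=\overline{F(b^{-1},b_T^{-1}k)} .
\]
Then $\tilde J$ is an antiunitary involution. Let $\tilde M$ be generated by the $\tilde L(g)$ and the multiplications by continuous functions $f(k)$.

\begin{theorem}\label{T1}
Let $G$ be a connected Lie group with an $\Ad$-invariant inner product. The vacuum is cyclic and separating for $M$, with modular conjugation $J$ and modular operator $\Delta=\Delta_{\mathbb C}$, where $\mathbb C$ is the trivial module. In particular,
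\[
M'=N .
\]
If $G$ is compact, then $\Omega\otimes1$ is cyclic and separating for $\tilde M$, with modular conjugation $\tilde J$ and modular operator $\tilde\Delta=\bigoplus_V\Delta_V$. The sum is over the isotypic components $V$ of $L^2(G)$.
\end{theorem}

\begin{proof}
We treat $\tilde M$. The proof for $M$ is obtained by omitting the variable $k$ and taking $f=1$, and does not use compactness.

Let $f$ range over the finite sums of matrix coefficients of $G$. The products $f\tilde L(g)$ span a weakly dense $*$-subalgebra, and
\[
f\tilde L(g)(\Omega\otimes1)=e^{-\|u\|^2/2}\,\mathrm e(u)\otimes f,\qquad u=\tfrac12g'g^{-1}.
\]
Every real $u\in L^2$ occurs, so the vector is cyclic. Conjugation by $\tilde J$ turns $\tilde L(g)$ into $R(g)\otimes1$ and $f(k)$ into $\bar f(b_T^{-1}k)$. These operators commute with $\tilde M$. Thus the vector is also cyclic for $\tilde M'$, and hence separating for $\tilde M$.

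The operator $S_0$ of (F1) is given by
\begin{equation}\label{S0}
S_0(\mathrm e(u)\otimes f)=\mathrm e(-\Ad(g^{-1})u)\otimes\pi(g_T^{-1})\bar f .
\end{equation}
Let $D$ be the closure of the linear operator $\tilde JS_0$. By uniqueness of the polar decomposition, it is enough to prove that $D=\tilde\Delta^{1/2}$.

\emph{The matrix elements of $D$.} Put $z=bg^{-1}$. Inversion replaces $\dd B$ by $-\Ad(b^{-1})\dd B$, so \eqref{S0} gives
\[
D(\mathrm e(u)\otimes f)=\mathcal E(\Ad(z)u)\,\pi(z_T)f .
\]
For real $v\in L^2$ we have
\[
\mathcal E(v)\,\mathcal E(\Ad(z)u)=\mathcal E(v+\Ad(z)u)\exp\int_0^T\langle v,\Ad(z)u\rangle\dd t .
\]
Since $|v+\Ad(z)u|\le|v|+|u|$, the measure $\hat\mu=\mathcal E(v+\Ad(z)u)\mu$ is a probability. By Girsanov's theorem, $\hat B=B-\int(v+\Ad(z)u)\dd t$ is a Brownian motion under $\hat\mu$. Moreover,
\[
\dd z=(\circ\dd B)z-2zu\,\dd t=(\circ\dd\hat B)z+(vz-zu)\dd t .
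\]
Consequently $\hat b=\gamma^vz(\gamma^u)^{-1}$ satisfies $\dd\hat b=(\Ad(\gamma^v)\circ\dd\hat B)\hat b$, and has law $\mu$ under $\hat\mu$. Substituting $z=(\gamma^v)^{-1}\hat b\gamma^u$, we obtain
\begin{align*}
\langle\mathrm e(v)\otimes f_1,D(\mathrm e(u)\otimes f)\rangle
&=\int\exp\Big\{\int_0^T\langle v,\Ad(z)u\rangle\dd t\Big\}\langle f_1,\pi(z_T)f\rangle\,\dd\hat\mu\\
&=\int\langle\Phi(v,f_1),\Pi(b)\Phi(u,f)\rangle\,\mu(\dd b).
\end{align*}
Here $\Pi(b)$ acts at the chain $\omega$ as $\bigotimes_{t\in\omega}\Ad(b_t)\otimes\pi(b_T)$.

Let $\omega=\{t_1<\dots<t_n\}$, $t_0=0$ and $t_{n+1}=T$. The increments $d_j=b_{t_j}b_{t_{j-1}}^{-1}$ are independent. At $\omega$ we have $\Pi(b)=\rho_{n+1}(d_{n+1})\cdots\rho_1(d_1)$, where $\rho_j$ is the action of $G$ on the factors at times $\ge t_j$. By It\^o's formula, the mean of $\rho_j(d_j)$ is $\exp\{-\frac12(t_j-t_{j-1})C_t\}$ for any $t\in(t_{j-1},t_j)$. These operators commute, so the mean of $\Pi(b)$ is $e^{-H/2}$. Thus
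\begin{equation}\label{kernel}
\langle\mathrm e(v)\otimes f_1,D(\mathrm e(u)\otimes f)\rangle=\langle\Phi(v,f_1),e^{-H/2}\Phi(u,f)\rangle .
\end{equation}
In particular, $D$ is symmetric.

\emph{Self-adjointness.} The curve $s\mapsto\mathrm e(su)\otimes f$ is smooth, and by \eqref{S0} so is its image under $D$. As $D$ is closed, the Taylor coefficients $\mathrm e_n(u)\otimes f$ belong to its domain, and $D$ commutes with differentiation along the curve. Let $\mathcal P$ be the span of all these coefficients.

Replace $u,v$ by $su,s_1v$ in \eqref{kernel} and compare Taylor coefficients. Lemmas \ref{L3} and \ref{L2}(a) give
\[
\langle\eta,D\xi\rangle=\langle e^Y\eta,e^{-H/2}e^Y\xi\rangle=\langle\eta,\tilde\Delta^{1/2}\xi\rangle,\qquad\xi,\eta\in\mathcal P .
\]
So $D$ and $\tilde\Delta^{1/2}$ agree on $\mathcal P$, which is a core for $\tilde\Delta^{1/2}$ by Lemma \ref{L2}(b). Thus the symmetric operator $D$ extends the self-adjoint operator $\tilde\Delta^{1/2}$, and the two are equal. The identity $M'=JMJ=N$ now follows from (F1).
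\end{proof}

Call a faithful normal state \emph{weakly mixing} if the only eigenvectors of its modular operator are the multiples of its cyclic vector.

\begin{lemma}\label{L4}
An algebra $Q\ne\mathbb C$ with a weakly mixing state is a factor of type $\mathrm{III}_1$. Weak mixing passes to tensor products, and to fixed-point algebras of groups of state-preserving automorphisms.
\end{lemma}

\begin{proof}
If $a$ is fixed by the modular group, then $a\Omega$ is fixed by $\Delta$, so $a$ is a scalar. In particular $Q$ is a factor. The operator $\Delta$ has no eigenvalues on the non-zero space $\Omega^\perp$, so its spectrum is uncountable. By (F2) it is $[0,\infty)$.

The assertion on tensor products holds because the convolution of a non-atomic measure with any finite measure is non-atomic. A fixed-point algebra is invariant under the modular group, so (F1) applies to it.
\end{proof}

\begin{theorem}\label{T2}
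Let $G\ne\{e\}$ be as in Theorem \ref{T1}. Then $M$ is injective, and the following conditions are equivalent:
\begin{enumerate}
\item[(i)] $\g$ is semisimple;
\item[(ii)] the vacuum state of $M$ is weakly mixing;
\item[(iii)] $M\cong\mathcal R_\infty$;
\item[(iv)] $M$ is a factor.
\end{enumerate}
When they hold, $G$ is compact and the state of $\tilde M$ given by $\Omega\otimes1$ is weakly mixing.
\end{theorem}

\begin{proof}
We obtain injectivity by averaging. Asymptotically invariant Gaussian measures on path groups go back to Malliavin and Malliavin \cite{MM2}; see also \cite{Pe}. Here the measures must be carried by $\mathcal G$ itself.

Let $w$ be the stationary solution of $\dd w=-nw\,\dd t+n^2\dd B$, whose coordinates have variance $n^3/2$. Let $\nu_n$ be the law of the path $g\in\mathcal G$ with $g'g^{-1}=w$. Fix a smooth $h\in\mathcal G$ and put $p=h'h^{-1}$. The logarithmic derivative of $hg$ is $w^h=p+\Ad(h)w$. It satisfies $w^h_0=w_0+p_0$ and
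\[
\dd w^h=-nw^h\dd t+(p'+np+[p,w^h])\dd t+n^2\Ad(h)\dd B .
\]
By Girsanov's theorem, the relative entropy of $h\nu_n$ with respect to $\nu_n$ is
\[
\frac{|p_0|^2}{n^3}+\frac1{2n^4}\,\mathrm E\int_0^T|p'+np+[p,w^h]|^2\dd t=O(1/n).
\]
Pinsker's inequality gives $\|h\nu_n-\nu_n\|\to0$ in total variation.

Take a pointwise weak cluster point of the maps
\[
\mathcal B(\F)\ni a\mapsto\int L(g)aL(g)^*\,\nu_n(\dd g).
\]
It has norm one and fixes $M'$. Its values commute with $L(h)$ for smooth $h$, and so with $M$. Thus $M'$ is injective, and so is $M$.

(i) $\Rightarrow$ (ii). The group $G$ is compact by Weyl's theorem. We compute $\ker H$ for each isotypic component $V$. If $V$ is non-trivial, then for $t$ after the last point of $\omega$ the operator $C_t$ is the Casimir operator of $V$, which is strictly positive. If $V=\mathbb C$ and $\omega\neq\emptyset$, then for $t$ just before the last point of $\omega$ it is the Casimir operator of $\g$, which is strictly positive by semisimplicity. So the kernel of $H$ in $\F\otimes L^2(G)$ is spanned by $\Omega\otimes1$. Theorem \ref{T1} and Lemma \ref{L2}(c) give weak mixing for both $M$ and $\tilde M$.

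(ii) $\Rightarrow$ (iii) follows from Lemma \ref{L4}, injectivity and (F3). The implication (iii) $\Rightarrow$ (iv) is trivial.

(iv) $\Rightarrow$ (i). The algebra $\g$ is reductive. If $X\ne0$ were central in it, the path $g_t=\exp tX$ would give a non-scalar central element $L(g)$ of $M$.
\end{proof}

\begin{example}[Commutative state]
If $G$ is abelian and $V=\mathbb C$, then $Y=H=0$ and $\Delta=1$. The algebra $M=N$ is the maximal abelian algebra of a classical Wiener process.
\end{example}

\begin{example}[One-particle spectrum]
Let $\g$ be simple, with adjoint Casimir constant $c>0$. For a one-particle vector $u$ we have $Yu=0$ and $(Hu)(t)=ct\,u(t)$. By \eqref{block}, the spectral measure of $\log\Delta$ in $u$ is the mixture, with weight $|u(t)|^2\dd t$, of the normal laws of mean $-2ct$ and variance $4ct$.
\end{example}

\part{Commutation theorems for loop groups and general path groups}

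\section{Introduction}

Two restrictions of Part 1 remain to be removed: the paths had a free end, and the inner product was invariant. The end point is fixed by means of $\tilde M$ and a section of the map $g\mapsto g_T$, as in Mackey's theory of induced representations. For a non-invariant inner product, the right translations detect the coset path $Kb_t$ through a quadratic variation. This reduces the problem to the identity component of $K$, where Part 1 applies.

\section{Loop groups and the energy representations in dimension one}

In this section $G$ is compact semisimple and the inner product is invariant. Put
\[
\mathcal G_0=\{g\in\mathcal G:g_T=e\},\qquad M_0=L(\mathcal G_0)''.
\]
Let $\mathcal A$ be the algebra of multiplications by bounded functions of $b_T$, and put $P=M\vee\mathcal A$. For $k\in G$ let $\Theta(k)F(b)=F(k^{-1}bk)$. This is the operator \eqref{energy} of the constant map $k$, and it commutes with $J$.

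Choose a Borel branch of the logarithm which is continuous at $e$, with $\log e=0$. Then $\sigma(k)_t=\exp(tT^{-1}\log k)$ is a path in $\mathcal G$ ending at $k$.

\begin{lemma}\label{L5}
The algebra $P$ has a weakly mixing state invariant under conjugation by $\Theta(G)$. Moreover,
\[
M_0'=N\vee\mathcal A=JPJ,\qquad M_0\cong\mathcal R_\infty .
\]
\end{lemma}

\begin{proof}
In $L^2(\mathcal W\times G)$ consider the unitary operators
\[
(ZF)(b,k)=F(b,b_T^{-1}k),\qquad\Sigma_L=\int^\oplus L(\sigma(k))\dd k,\qquad\Sigma_R=\int^\oplus R(\sigma(k))\dd k .
\]
Conjugation by $\Sigma_R$ fixes $L(g)\otimes1$ and turns $f(b_T)$ into $f(b_Tk)$. Conjugation by $Z$ turns these into $\tilde L(g)$ and $f(k)$. Hence $P\cong\tilde M$. By Theorem \ref{T2}, the formula
\[
\psi(f(b_T)L(g))=\varphi(g)\int_Gf\,\dd k
\]
defines a weakly mixing state of $P$. The formula also shows its invariance under $\Theta(G)$.

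Next, the normal homomorphism $\delta(a)=\Sigma_L^*Z(a\otimes1)Z^*\Sigma_L$ satisfies
\[
(\delta(L(g))F)(k)=L\big(\sigma(k)^{-1}g\,\sigma(g_T^{-1}k)\big)F(g_T^{-1}k),
\]
and the path on the right is a loop. So $\delta(M)\subset M_0\bar\otimes\mathcal B(L^2(G))$. Taking the expectation in a unit vector $f\in L^2(G)$ gives a unital completely positive map $E_f:M\to M_0$.

If $a\in M\cap\mathcal A'$, then $a\otimes1$ commutes with $Z$, and
\[
E_f(a)=\int|f(k)|^2L(\sigma(k))^*aL(\sigma(k))\dd k .
\]
This tends weakly to $a$ as the support of $f$ shrinks to $e$. Hence $M\cap\mathcal A'\subset M_0$, and the opposite inclusion is clear. Theorem \ref{T1} now gives $M_0'=N\vee\mathcal A=JPJ$. By Lemma \ref{L4}, $M_0$ is a $\mathrm{III}_1$ factor. A cluster point of the maps $E_f$ is a norm-one projection of $M$ onto $M_0$, so $M_0$ is injective.
\end{proof}

Let $\mu_k$ be the law of the Brownian bridge from $e$ to $k$. Left translation by $g\in\mathcal G$ takes $\mu_k$ to a measure equivalent to $\mu_{g_Tk}$ for \emph{every} $k$; compare \cite{MM1}. Indeed, the midpoint $b_{T/2}$ has a positive density, and given the midpoint the two halves are independent bridges. For almost every midpoint, the required equivalence on the first half follows by disintegrating the quasi-invariance of unpinned Wiener measure. On the second half it follows in the same way after reversing time. Inversion gives the corresponding statement for right translations.

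In particular, $\mathcal G_0$ has left and right regular representations in $L^2(\mu_e)$. Denote their von Neumann algebras by $M_e$ and $N_e$.

\begin{theorem}\label{T3}
For the based loop group of a compact connected semisimple Lie group,
\[
M_e'=N_e,\qquad M_e\cong N_e\cong\mathcal R_\infty .
\]
\end{theorem}

\begin{proof}
Write a path ending at $k$ in two ways, $b=\sigma(k)\ell_1=\ell_2\sigma(k)$, with loops $\ell_1,\ell_2$. In either system of coordinates $\mu$ is equivalent to $\mu_e\times\dd k$. We obtain two identifications of $\F$ with $L^2(\mu_e)\otimes L^2(G)$.

In the second, $M_0=M_e\otimes1$. So $M_e\cong\mathcal R_\infty$ by Lemma \ref{L5}, and inversion of loops gives $N_e\cong M_e$.

In the first coordinates, left translation by $g$ translates $k$ and multiplies $\ell_1$ on the left by the loop $\sigma(g_Tk)^{-1}g\sigma(k)$. Hence $M\subset M_e\bar\otimes\mathcal B(L^2(G))$ there. Likewise $N\subset N_e\bar\otimes\mathcal B(L^2(G))$ in the second coordinates.

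Let $a\in M_e'$. The operator which is $a\otimes1$ in the first coordinates belongs to $M'=N$. In the second coordinates it is the field $k\mapsto U_kaU_k^*$, where $U_k$ is the unitary operator induced by $\ell\mapsto\sigma(k)\ell\sigma(k)^{-1}$. Therefore $U_kaU_k^*\in N_e$ for almost all $k$. Since $\mathcal G_0$ is normal in $\mathcal G$, each $U_k$ normalizes $N_e$, and so $a\in N_e$. The opposite inclusion is clear.
\end{proof}

\begin{theorem}\label{T4}
Let $G$ be compact, connected and semisimple, and let $X$ be a connected one-dimensional Riemannian manifold without boundary. The energy representation of $C_c^\infty(X,G)$ generates a factor isomorphic to $\mathcal R_\infty$.
\end{theorem}

\begin{proof}
Up to isometry there are four cases.

\emph{The interval $(0,T)$.} Smooth compactly supported maps are dense in $\mathcal G_0$. So the algebra is $M_0$, and Lemma \ref{L5} applies.

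\emph{The circle of length $T$.} Every loop is a constant times a based loop, so the algebra is $M_0\vee\Theta(G)''$. Its commutant is the fixed-point algebra $(JPJ)^G$. This is injective, by averaging over $G$, and has a weakly mixing state by Lemmas \ref{L4} and \ref{L5}.

It remains to see that $P^G\neq\mathbb C$. For $g\ne e$, the average of $\Theta(k)L(g)\Theta(k)^*$ takes $\Omega$ to a non-zero multiple of $\int\mathrm e(\Ad(k)u)\dd k$. The scalar product of this integral with $\mathrm e_2(u)$ is $\frac12\int\langle u,\Ad(k)u\rangle^2\dd k>0$, so the average is not a scalar. Lemma \ref{L4}, (F2) and (F3) finish this case.

\emph{The half-line.} Let $M_\infty$ be generated by the finite-energy paths which start at $e$ and are eventually constant. Such a path can be returned to $e$ along a geodesic on $[n,2n]$, at energy cost $O(1/n)$. By \eqref{energy}, $M_\infty$ is therefore the algebra in question.

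The Fock space $\F_\infty$ is the closure of the increasing union of the spaces $\F_T$ of functions of $b|_{[0,T]}$. The operator $JS_0$ is the union of the corresponding operators for finite $T$. Each of these is non-negative and essentially self-adjoint in $\F_T$ by Theorem \ref{T1}. Hence $1+JS_0$ has dense range, and $JS_0$ is essentially self-adjoint. So $J$ is again the modular conjugation, and $M_\infty'=JM_\infty J=:N_\infty$. Each $\F_T$ reduces the modular operator, so the vacuum state is weakly mixing.

In the independent coordinates $b|_{[0,T]}$ and $b_T^{-1}b_{T+\cdot}$, a path constant after $T$ acts only on the first coordinate. Such paths therefore generate an injective algebra. By (F3) and Lemma \ref{L4}, $M_\infty\cong\mathcal R_\infty$.

\emph{The line.} By the same slow return to $e$, the algebra contains the operators of all finite-energy maps which are constant near $+\infty$ and near $-\infty$. Splitting the line at zero shows that it is generated by $M_\infty\bar\otimes M_\infty$ and the constant maps. Its commutant is $(N_\infty\bar\otimes N_\infty)^G$, and we conclude as for the circle.
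\end{proof}

\section{The commutation theorem for an arbitrary connected Lie group}

Now let $G$ be any connected Lie group, with any inner product on $\g$, and define $\mu$ by \eqref{BM}. For $h\in\mathcal G$ and $p=h'h^{-1}$, the path $bh$ is driven by $\dd B+\Ad(b)p\,\dd t$. The drift is square integrable along every continuous path, and $\mu$ is quasi-invariant under right translations \cite{Sh2}. The right regular representation is
\begin{equation}\label{Rgen}
(R(h)F)(b)=\mathcal E(-\Ad(b)p)^{1/2}F(bh).
\end{equation}

Let $K$ be the closed subgroup of those $k$ for which $\Ad k$ is orthogonal. Write $\kk$ for its Lie algebra and $\m=\kk^\perp$; both are $\Ad K$-invariant. Let $\mathcal K\subset\mathcal G$ consist of the paths with values in $K$.

The path $gb$ is driven by $\Ad(g)\dd B+g'g^{-1}\dd t$. For $g\in\mathcal K$ its law is equivalent to $\mu$, so $L(g)$ is defined. For $g\notin\mathcal K$ its law is singular to $\mu$, because the quadratic variations differ.

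Part 1 applies to the identity component of $K$. We mark the resulting objects with the subscript $K$.

\begin{theorem}\label{T5}
For every connected Lie group $G$ and every inner product on $\g$,
\[
R(\mathcal G)'=L(\mathcal K)''.
\]
More precisely, let $\F_\m$ be the $L^2$ space of Brownian motion in $\m$. There is an identification $L^2(\mathcal W,\mu)=\F_K\otimes\F_\m$ under which
\[
L(\mathcal K)''=M_K\otimes1,\qquad R(\mathcal G)''=N_K\bar\otimes\mathcal B(\F_\m).
\]
\end{theorem}

\begin{proof}
\emph{Coordinates.} Write $B=B^\kk+B^\m$, and let $\kappa$ solve $\dd\kappa=(\circ\dd B^\kk)\kappa$, $\kappa_0=e$. Then $b=\kappa\chi$, where
\[
\dd\chi=(\circ\dd\xi)\chi,\qquad\xi=\int\Ad(\kappa^{-1})\dd B^\m .
\]
Since $\kappa$ is independent of $B^\m$, the process $\xi$ is a Brownian motion in $\m$ independent of $\kappa$. This gives the tensor decomposition. For $g\in\mathcal K$ we have $L(g)=L_K(g)\otimes1$.

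For $h\in\mathcal G$ put $q=\Ad(\chi)h'h^{-1}$, and define $\theta\in\mathcal K$ and $\xi^h$, both functions of $\xi$, by
\begin{equation}\label{skew}
\theta'\theta^{-1}=q^\kk,\qquad\dd\xi^h=\Ad(\theta^{-1})(\dd\xi+q^\m\dd t).
\end{equation}
The path $\theta^{-1}\chi h$ is driven by $\xi^h$. So $b\mapsto bh$ becomes $(\kappa,\xi)\mapsto(\kappa\theta,\xi^h)$. On $\F_K$-valued functions of $\xi$ this means
\begin{equation}\label{Rskew}
(R(h)F)(\xi)=r_h(\xi)R_K(\theta)F(\xi^h),
\end{equation}
with a positive scalar Radon--Nikodym factor $r_h$.

\emph{Functions of $\xi$ belong to $R(\mathcal G)''$.} Fix a step function $p:[0,T]\to\g$. Let $\epsilon_n$ be the Rademacher functions on $[0,T]$, and define $h_n$ by $h_n'h_n^{-1}=\epsilon_np$. Then $h_n\to e$ uniformly. The multiplier in \eqref{Rgen} is $\exp\{-\frac12I_n-\frac14Q\}$, where
\[
I_n=\int_0^T\langle\Ad(b)p,\epsilon_n\dd B\rangle,\qquad Q=\int_0^T|\Ad(b)p|^2\dd t .
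\]

The Gaussian pair $(B,\int\epsilon_n\dd B)$ converges in law to a pair $(B,B^\circ)$ of independent Brownian motions. Approximate $\Ad(b)p$ by simple adapted integrands; the error in $I_n$ is small in probability, uniformly in $n$. It follows that $(b,I_n)$ converges in law to $(b,\int\langle\Ad(b)p,\dd B^\circ\rangle)$. Given $b$, the last integral is centred normal with variance $Q$.

The multipliers have norm one in $L^2$, so they are uniformly integrable. Testing \eqref{Rgen} on bounded continuous functions, we find that $R(h_n)$ converges weakly to multiplication by
\[
\exp\{\tfrac18Q-\tfrac14Q\}=e^{-Q/8}.
\]

As $p$ varies, these functions generate the $\sigma$-field of the quadratic forms $X\mapsto|\Ad(b_t)X|^2$. By the definition of $K$, this is the $\sigma$-field of the coset path $Kb_t=K\chi_t$. The subspaces $\m k\subset T_kG$ define a connection on the principal bundle $G\to K\backslash G$, and $\chi$ is the stochastic horizontal lift of the coset path. Such a lift is unique and is measurable with respect to the base process \cite{Sh1}. Hence, up to null sets, this $\sigma$-field is that of $\xi$.

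\emph{The commutant.} Let $a\in R(\mathcal G)'$. By the preceding step, $a$ is a bounded measurable field $a(\xi)\in\mathcal B(\F_K)$. By \eqref{Rskew}, for each $h$,
\begin{equation}\label{cov}
a(\xi^h)=R_K(\theta)^*a(\xi)R_K(\theta)\quad\text{almost surely}.
\end{equation}
We claim that this remains true when $q$ in \eqref{skew} is replaced by any deterministic $q_\infty\in L^2([0,T];\g)$.

Choose adapted step processes $\chi^n$, each with only countably many possible paths, which converge to $\chi$ uniformly almost surely. For instance, sample $\chi$ at the left ends of a fine partition and round the values to a countable dense set. Define a random path $h_n$ by $h_n'h_n^{-1}=\Ad(\chi^n)^{-1}q_\infty$. It takes countably many values, and stochastic integrals agree almost surely on any event where their integrands agree. So \eqref{cov} holds for the pair $(\theta_n,\xi_n)$ given by \eqref{skew} with the adapted process
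\[
q_n=\Ad(\chi(\chi^n)^{-1})\,q_\infty .
\]

Almost surely $q_n\to q_\infty$ in $L^2$. Thus $R_K(\theta_n)\to R_K(\theta_\infty)$ strongly, and $\xi_n\to\xi_\infty$ uniformly in probability. Switch off the drift of $\xi_n$ when $\int|q_n|^2\dd t$ reaches $\|q_\infty\|^2+1$. This changes $\xi_n$ only on an event of probability tending to zero. The modified process is a Brownian motion plus an adapted drift of bounded energy. Its law has relative entropy at most $\frac12(\|q_\infty\|^2+1)$ with respect to Wiener measure. These laws are therefore uniformly absolutely continuous. By Lusin's theorem, each matrix element of $a(\xi_n)$ converges in probability to that of $a(\xi_\infty)$. This proves the claim.

If $q_\infty$ takes values in $\m$, the claim reads $a(\xi+\int q_\infty\dd t)=a(\xi)$. Wiener measure is ergodic under Cameron--Martin translations, so $a(\xi)$ is a constant operator $a_0$. If $q_\infty$ takes values in $\kk$, the claim now says that $a_0$ commutes with $R_K(\theta_\infty)$, and $\theta_\infty$ is an arbitrary element of $\mathcal K$. By Theorem \ref{T1}, $a_0\in N_K'=M_K$.

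Conversely, left and right translations commute. Hence $R(\mathcal G)'=M_K\otimes1$, and taking commutants completes the proof.
\end{proof}

Theorems \ref{T2} and \ref{T5} together give the following classification.

\begin{corollary}\label{C1}
The algebra $R(\mathcal G)''$ is always injective. It is the algebra of all bounded operators if $\kk=0$. It is isomorphic to $\mathcal R_\infty$ if $\kk$ is non-zero and semisimple. In all other cases it is not a factor.
\end{corollary}

\begin{remark}
Ismagilov conjectured that a right regular representation of an infinite-dimensional group is irreducible exactly when the measure is ergodic for right translations and singular to all its non-trivial left translates; see \cite{Ko}. This holds for all the Wiener measures \eqref{BM}. Indeed, the singularity condition says that $\mathcal K$ is trivial, that is, $\kk=0$. By Corollary \ref{C1} this is equivalent to irreducibility, and irreducibility implies ergodicity.
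\end{remark}

\begin{example}
All three cases occur for $G=SU(2)$. Diagonalize the inner product with respect to the Killing form. Three distinct eigenvalues give $\kk=0$ and an irreducible representation. Exactly two equal eigenvalues give $\kk\cong\mathbb R$ and an algebra of type I with non-trivial centre. Three equal eigenvalues give the energy state and the factor $\mathcal R_\infty$.

For $G=SL(n,\mathbb R)$ with the inner product $\operatorname{tr}(X_1^{\mathsf T}X_2)$ we have $K=SO(n)$. Its path group generates $\mathcal R_\infty$ for every $n\ge3$.
\end{example}

\end{document}
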